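\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{ass}{Assumption}
\newtheorem{mydef}{Definition}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathbf H}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathrm D}
\newcommand{\vfi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Second-order regularity up to a no-slip boundary\\ for the $\vfi$-Stokes and $\vfi$-Navier--Stokes systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the natural second-order estimate $\nabla\V(\D u)\in L^2$, up to a no-slip boundary, for the stationary and the evolutionary Stokes systems with Orlicz growth. It holds on every smooth bounded domain, in every dimension. This covers the $p$-Stokes system for all $1<p<\infty$, degenerate or not. In three dimensions the estimate was open for every $p\neq2$. As an application, three-dimensional power-law fluids in a bounded container have global strong solutions with this regularity for all $p\ge 11/5$, as they do in the periodic case.
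\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with smooth boundary $\Gamma$. We study the stationary system
\begin{equation}\label{S}
-\dv\A(\D u)+\beta\,u\cdot\nabla u+\nabla\pi=f,\qquad \dv u=0,\qquad u|_\Gamma=0,\tag{S}
\end{equation}
and its evolutionary counterpart
\begin{equation}\label{E}
u_t-\dv\A(\D u)+\beta\,u\cdot\nabla u+\nabla\pi=f,\qquad \dv u=0,\qquad u|_\Gamma=0,\qquad u(0)=u_0.\tag{E}
\end{equation}
Here $\D u$ is the symmetric part of $\nabla u$, and $\beta=0$ (Stokes) or $\beta=1$ (Navier--Stokes). The stress $\A$ and its square root tensor $\V$ are generated by an N-function $\vfi$. The model case is
\begin{equation}\label{model}
\A(P)=(\delta+|P|)^{p-2}P,\qquad \V(P)=(\delta+|P|)^{\frac{p-2}2}P,\qquad 1<p<\infty,\quad\delta\ge0.
\end{equation}
We show that $\nabla\V(\D u)$ is square integrable on the whole of $\Omega$.

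\subsection*{Motivation and known results}
Testing the system with $-\Delta u$ formally bounds $\nabla\V(\D u)$ in $L^2$. For periodic flows this is legitimate. It underlies the theory of strong solutions in the monograph of M\'alek, Ne\v cas, Rokyta and R\r u\v zi\v cka \cite{MNRR}, which gives global strong solutions in three dimensions for $p\ge11/5$. Interior versions with Orlicz growth are due to Diening and Kaplick\'y \cite{DK} for the stationary Stokes system, and to Burczak and Kaplick\'y \cite{BK} for the evolutionary system without pressure. The latter paper is our starting point. The same regularity is the standing hypothesis in the finite element error analysis of these fluids, see \cite{BBDR}.

At a no-slip wall the test fails, because $\Delta u$ has a nonzero normal component and the pressure does not drop out. The usual remedy is to estimate tangential derivatives first and then solve the equations for the normal ones. This loses integrability whenever $p\ne2$. The following is known for $d=3$ and $\delta>0$.
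\begin{itemize}
\item M\'alek, Ne\v cas and R\r u\v zi\v cka \cite{MNR} constructed solutions of \eqref{E} for $9/4\le p<3$ with second derivatives in $L^{6/(p+1)}(\Omega)$.
\item For $p>2$ the exponents were improved by Beir\~ao da Veiga \cite{BdV}, and by Beir\~ao da Veiga, Kaplick\'y and R\r u\v zi\v cka \cite{BKR}. The latter reach $\nabla u\in L^{2p+2}$ for \eqref{S}, whereas the natural estimate gives $L^{3p}$.
\item For $p<2$, Berselli and R\r u\v zi\v cka \cite{BR17} obtained $\V(\D u)\in W^{1,s}(\Omega)$ with some $s<2$.
\item Regularity in time for $p\ge11/5$ was proved by Bul\'\i\v cek, Kaplick\'y and Pra\v z\'ak \cite{BKP}.
\end{itemize}
More is known for nondegenerate planar flows \cite{KMS}. For the system \emph{without pressure}, the natural estimate up to the boundary was established in increasing generality by Seregin and Shilkin \cite{SS}, Berselli and R\r u\v zi\v cka \cite{BR20,BR22}, and Behn and Diening \cite{BD}. The introduction of \cite{BD} records that with the pressure it is known only for quadratic growth.

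We remove the loss altogether, and we do so without estimating the pressure. The test function is the Stokes operator applied to $u$, plus a large multiple of a tangential Laplacian. The Stokes operator differs from $-\Delta$ by the gradient of a harmonic function. This is the \emph{Stokes pressure}, studied in the linear theory by Liu, Liu and Pego \cite{LLP}. At a no-slip wall it depends only on the \emph{differences of the boundary values of $\D u$}. We pair these with differences of the stress based at the same boundary point. The shifted N-functions of Diening and Ettwein \cite{DE} then bound the boundary contribution through the $H^{1/2}(\Gamma)$ norm of $\V(\D u)$, and a trace inequality absorbs it.

\subsection*{Outline of the paper}
Section~\ref{sec:pre} fixes the setting and Section~\ref{sec:main} states the theorems. Section~\ref{sec:aux} collects the tools, and the theorems are proved in Section~\ref{sec:prf}. Section~\ref{sec:rem} contains some remarks. The facts on N-functions that we use are in the Appendix.

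\section{Preliminaries}\label{sec:pre}
We write $\nu$ for the outer normal, $\rho(x)=\operatorname{dist}(x,\Gamma)$, $I=(0,T)$ with $T<\infty$, and $\Omega_I=\Omega\times I$. The norms of $L^s(\Omega)$ and $W^{m,s}(\Omega)$ are $\|\cdot\|_s$ and $\|\cdot\|_{m,s}$. Repeated indices are summed, and $a\sim b$ means that the ratio $a/b$ lies between two positive constants.

\subsection*{Orlicz growths}
\begin{ass}\label{ass}
The N-function $\vfi\in C^1([0,\infty))\cap C^2((0,\infty))$ satisfies, for some $G\ge1$,
\[
G^{-1}\vfi'(t)\le t\vfi''(t)\le G\,\vfi'(t)\qquad(t>0).
\]
\end{ass}
This is the good $\vfi'$ property of \cite{BK}, and it is in force throughout. The conjugate function is $\vfi^*$. We put
\[
a(t)=\vfi'(t)/t,\qquad \A(P)=a(|P|)P,\qquad \V(P)=\sqrt{a(|P|)}\,P,
\]
with $\A(0)=\V(0)=0$. We call $\vfi$ \emph{quadratic} if $\vfi''$ lies between two positive constants. Given a field $u$, we abbreviate
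\[
E=\D u,\qquad \sigma=\A(E),\qquad V=\V(E).
\]
Unless stated otherwise, constants depend only on $\Omega$, $G$ and the exponents involved.

\subsection*{Function spaces and forces}
The space $W^{1,\vfi}_{0,\dv}$ consists of the solenoidal fields $u\in W^{1,1}_0(\Omega)$ with $\vfi(|\nabla u|)\in L^1(\Omega)$. The smooth, compactly supported solenoidal fields, denoted by $C^\infty_{c,\dv}$, are dense in it. They are also dense in its intersections with $L^2$ and with $W^{1,2}$: one cuts off, corrects the divergence with Bogovski\u\i's operator and mollifies, see \cite{DRS,Gal}. We write $L^2_{\dv}$ for the closure of $C^\infty_{c,\dv}$ in $L^2$, $\PP$ for the orthogonal projection onto it, and
\[
\HH=W^{2,2}(\Omega)\cap W^{1,2}_{0,\dv}.
\]

The force may be measured in either of two ways, and all results hold for both.
\begin{itemize}
\item[(F1)] For any $\vfi$, let $\F(f)=\int_\Omega\vfi^*(|f|)+\vfi^*(|\nabla f|)$.
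\item[(F2)] If $\vfi''(t)\ge c_0(1+t)^{r-2}$ for some $r\in(1,2]$ and $c_0>0$, let $\F(f)=1+\int_\Omega|f|^{r'}$. Constants may then depend on $r$ and $c_0$ too.
\end{itemize}
For \eqref{model}, option (F2) allows $f\in L^{p'}$ when $p\le2$, and $f\in L^2$ when $p\ge2$ and $\delta>0$.

\subsection*{Notion of a weak solution}
\begin{mydef}
A weak solution of \eqref{S} is a field $u\in W^{1,\vfi}_{0,\dv}$, square integrable if $\beta=1$, such that
\[
\int_\Omega\big(\A(\D u)-\beta\,u\otimes u\big):\nabla w=\int_\Omega f\cdot w\qquad\text{for all }w\in C^\infty_{c,\dv}.
\]
A weak solution of \eqref{E} is a field $u\in L^\infty(I;L^2)$, with $u(t)\in W^{1,\vfi}_{0,\dv}$ for a.e.\ $t$ and $\vfi(|\nabla u|)\in L^1(\Omega_I)$, such that
\[
\int_{\Omega_I}-u\cdot w_t+\big(\A(\D u)-\beta\,u\otimes u\big):\nabla w=\int_{\Omega_I}f\cdot w+\int_\Omega u_0\cdot w(0)
\]
for all solenoidal $w\in C_c^\infty(\Omega\times[0,T))$.
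\end{mydef}
For $\beta=0$ weak solutions are unique, by strict monotonicity of $\A$. In the evolutionary case one tests the difference of two solutions with itself by means of Steklov averages.

\section{Main results}\label{sec:main}
\subsection*{Results for the Stokes systems}
\begin{theo}[stationary case]\label{th1}
Let $d\ge2$, $\beta=0$ and $\F(f)<\infty$. Then the weak solution of \eqref{S} satisfies $\V(\D u)\in W^{1,2}(\Omega)$ and
\[
\int_\Omega|\V(\D u)|^2+|\nabla\V(\D u)|^2\le C\,\F(f).
\]
\end{theo}

\begin{cor}\label{cor}
Let $d=3$ and $\beta=0$, let $\A$ be given by \eqref{model}, and let $u$ solve \eqref{S}.
\begin{itemize}
\item[(a)] If $p\le2$ and $f\in L^{p'}$, then $u\in W^{2,\frac{3p}{p+1}}(\Omega)$. If also $\delta>0$, then $\nabla\pi\in L^2(\Omega)$.
\item[(b)] If $p\ge2$, $\delta>0$ and $f\in L^2$, then $u\in W^{2,2}(\Omega)\cap W^{1,3p}(\Omega)$ and $\nabla\pi\in L^{\frac{3p}{2p-1}}(\Omega)$.
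\end{itemize}
\end{cor}

\begin{theo}[evolutionary case]\label{th2}
Let $d\ge2$, $\beta=0$, $u_0\in W^{1,\vfi}_{0,\dv}\cap W^{1,2}$ and $\int_I\big(\|f\|_2^2+\F(f)\big)\,dt<\infty$. Then the weak solution of \eqref{E} satisfies
\begin{multline}\label{est}
\esssup_{I}\int_\Omega\big(|\nabla u|^2+\vfi(|\D u|)\big)+\int_{\Omega_I}\big(|u_t|^2+|\nabla\V(\D u)|^2\big)\\
\le C\int_\Omega\big(|\nabla u_0|^2+\vfi(|\D u_0|)\big)+C\int_I\big(\|f\|_2^2+\F(f)\big)\,dt,
\end{multline}
where $C$ also depends on $T$.
\end{theo}
Neither theorem requires $\vfi''$ to be monotone, or $f$ to vanish on $\Gamma$.

\subsection*{Result for the Navier--Stokes systems}
\begin{theo}\label{th3}
Let $d=3$ and $\beta=1$. Suppose that $\vfi'(t)\ge c_1t^{p-1}$ for $t\ge1$, with $c_1>0$.
\begin{itemize}
\item[(a)] If $p>9/5$ and $\F(f)<\infty$, then every weak solution of \eqref{S} satisfies $\V(\D u)\in W^{1,2}(\Omega)$.
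\item[(b)] Let $p\ge11/5$. For every $T<\infty$ and all data as in Theorem~\ref{th2}, problem \eqref{E} has a weak solution for which the left-hand side of \eqref{est} is finite. If $\inf\vfi''>0$, it is the only weak solution.
\end{itemize}
\end{theo}

\section{Auxiliary results}\label{sec:aux}
Almost every $x\in\Omega$ has a unique nearest point $\bar x\in\Gamma$, and $x=\bar x-\rho(x)\nu(\bar x)$. For a function $F$ on $\Gamma$ and $m>0$, define the averages
\[
\av{F}_m(x)=\rho(x)^m\int_\Gamma\frac{F(y)}{|x-y|^{d-1+m}}\,dS_y,\qquad x\in\Omega.
\]
If $F\ge0$, they decrease in $m$, because $\rho(x)\le|x-y|$. We use the norm
\[
\|F\|_{1/2}^2=\int_\Gamma|F|^2\,dS+\int_\Gamma\int_\Gamma\frac{|F(y)-F(z)|^2}{|y-z|^d}\,dS_y\,dS_z .
\]
The trace theorem gives $\|F\|_{1/2}\le C\|F\|_{1,2}$.

\begin{lem}\label{lem:av}
For each $m>0$ we have $\av1_m\sim1$. For $m>1$ and $h\ge0$,
\begin{equation}\label{av1}
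\int_\Omega\rho^{-2}\av{h(\cdot,\bar x)}_m(x)\,dx\le C\int_\Gamma\int_\Gamma\frac{h(y,z)}{|y-z|^d}\,dS_y\,dS_z .
\end{equation}
For $F\in W^{1,2}(\Omega)$,
\begin{equation}\label{hardy}
\int_\Omega\rho^{-2}|F(x)-F(\bar x)|^2\,dx\le C\|F\|_{1,2}^2 .
\end{equation}
If $d=3$ and $1<s<\infty$, then
\begin{equation}\label{av2}
\|\av{F}_2\|_{3s/2}\le C\|F\|_{L^s(\Gamma)} .
\end{equation}
\end{lem}
\begin{proof}
For $y\in\Gamma$ we have $|x-y|\sim\rho(x)+|\bar x-y|$. A surface ball of radius $t\le\operatorname{diam}\Omega$ has measure comparable to $t^{d-1}$. Together these give $\av1_m\sim1$.

The map $(z,t)\mapsto z-t\nu(z)$ is Lipschitz on $\Gamma\times(0,\operatorname{diam}\Omega)$. By the area formula,
\begin{equation}\label{area}
\int_\Omega H(\bar x,\rho(x))\,dx\le C\int_\Gamma\int_0^{\operatorname{diam}\Omega}H(z,t)\,dt\,dS_z\qquad(H\ge0).
\end{equation}
Now \eqref{av1} follows from $\int_0^\infty t^{m-2}(t+\ell)^{1-d-m}\,dt=C\ell^{-d}$, valid for $m>1$.

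In a collar of $\Gamma$, \eqref{hardy} is the one-dimensional Hardy inequality along the normals. Outside the collar it follows from \eqref{area} and the trace theorem.

Let $d=3$ and let $M$ be the maximal operator on $\Gamma$. A dyadic decomposition and H\"older's inequality give
\[
|\av F_2(x)|\le C\min\big\{MF(\bar x),\ \rho^{-2/s}\|F\|_{L^s(\Gamma)}\big\}.
\]
Since $\int_0^\infty\min\{A,Bt^{-2/s}\}^{3s/2}dt=\frac32A^sB^{s/2}$, estimate \eqref{av2} follows from \eqref{area} and the maximal theorem.
\end{proof}

\begin{lem}[extension of the trace]\label{lem:ext}
For $F\in W^{1,2}(\Omega)$ put $F^\flat=\av F_2/\av1_2$. Then $F-F^\flat\in W^{1,2}_0(\Omega)$ and
\begin{equation}\label{ext}
|F^\flat(x)-F(\bar x)|+\rho(x)|\nabla F^\flat(x)|\le C\av{|F-F(\bar x)|}_2(x).
\end{equation}
\end{lem}
\begin{proof}
The kernel $k(x,y)$ of $F\mapsto F^\flat$ has integral $1$ in $y$, and $|\nabla_xk|\le Ck/\rho$. This gives \eqref{ext}. By the Cauchy--Schwarz inequality, \eqref{av1} and \eqref{hardy}, both $\nabla F^\flat$ and $(F-F^\flat)/\rho$ belong to $L^2$. Hence $F-F^\flat\in W_0^{1,2}$.
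\end{proof}

For $u\in\HH$, the \emph{Stokes pressure} is the function $q\in W^{1,2}(\Omega)$ of zero mean defined by
\[
\PP\Delta u=\Delta u-\nabla q.
\]

\begin{lem}\label{lem:q}
The function $q$ is harmonic. For every $x\in\Omega$ and every constant matrix $U$,
\begin{equation}\label{q}
\rho(x)^m|\nabla^mq(x)|\le C\av{|\nabla u-U|}_m(x),\qquad m=1,2.
\end{equation}
Moreover, for every matrix field $F\in W^{1,2}_0(\Omega)$,
\begin{equation}\label{qparts}
\int_\Omega\dv F\cdot\nabla q=-\int_\Omega F:\nabla^2q .
\end{equation}
\end{lem}
\begin{proof}
Put $\omega_{ij}=(\partial_ju_i-U_{ij})-(\partial_iu_j-U_{ji})$. Since $\dv u=0$, we have $\Delta u_i=\partial_j\omega_{ij}$. As $\omega$ is antisymmetric, for $\zeta\in C^\infty(\overline\Omega)$ we get
\begin{equation}\label{qweak}
\int_\Omega\nabla q\cdot\nabla\zeta=\int_\Omega\partial_j\omega_{ij}\,\partial_i\zeta=\int_\Gamma\omega_{ij}\nu_j\,\partial_i\zeta\,dS.
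\end{equation}
In particular $q$ is harmonic.

Let $N$ be the symmetric Neumann function of $\Omega$, so that $-\Delta_yN(x,\cdot)=\delta_x-|\Omega|^{-1}$ and $\partial_\nu N(x,\cdot)=0$. In \eqref{qweak} take $\zeta=\int N(x,\cdot)h(x)\,dx$, with $h\in C_c^\infty(\Omega)$ arbitrary. This yields
\[
q(x)=\int_\Gamma\omega_{ij}(y)\nu_j(y)\,\partial_{y_i}N(x,y)\,dS_y .
\]
So \eqref{q} follows from the classical bound
\begin{equation}\label{neu}
|\nabla_x^m\nabla_yN(x,y)|\le C|x-y|^{1-d-m},\qquad m=1,2.
\end{equation}

We recall why \eqref{neu} holds. Let $x_0\in\overline\Omega$ and $\ell\le\operatorname{diam}\Omega$. If $v$ is harmonic in $\Omega\cap B_\ell(x_0)$ and $\partial_\nu v=0$ on $\Gamma\cap B_\ell(x_0)$, local regularity for the Neumann problem gives
\[
|\nabla^mv(x_0)|\le C\ell^{1-m-d/2}\|\nabla v\|_{L^2(\Omega\cap B_\ell(x_0))}.
\]
Let $\ell=|x-y|/3$, and let $H\in C^\infty_c(\Omega\cap B_\ell(y))$ be a vector field. The function $v=\int\nabla_zN(\cdot,z)\cdot H(z)\,dz$ satisfies $\|\nabla v\|_2\le\|H\|_2$, and the local estimate applies to it at $x$. By duality, the norm of $\nabla^m_x\nabla_zN(x,\cdot)$ in $L^2(\Omega\cap B_\ell(y))$ is at most $C\ell^{1-m-d/2}$. The local estimate for the gradient of $\nabla_x^mN(x,\cdot)$ at $y$ now gives \eqref{neu}.

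Finally, \eqref{q} with $U=\nabla u(\bar x)$ and \eqref{av1} show that $\rho\nabla^2q\in L^2$. By Hardy's inequality, \eqref{qparts} therefore extends from $C_c^\infty$ to $W^{1,2}_0$.
\end{proof}

Next we introduce tangential derivatives. Let $\tilde\rho\in C^\infty(\overline\Omega)$ agree with $\rho$ near $\Gamma$. Below, $X$ runs through the fields
\[
(\partial_i\tilde\rho)\,e_j-(\partial_j\tilde\rho)\,e_i,\qquad1\le i<j\le d.
\]
They are solenoidal and tangent to $\Gamma$, so $\partial_X=X\cdot\nabla$ can be integrated by parts without boundary terms. Near $\Gamma$ we have $\sum_X|\partial_XF|^2=|\nabla F|^2-|\nabla\rho\cdot\nabla F|^2$. The Lie derivative
\[
L_Xu=\partial_Xu-u\cdot\nabla X
\]
preserves solenoidality. It maps $\HH$ into $W^{1,2}_{0,\dv}$. It also preserves $C^\infty_{c,\dv}$, and hence maps $W^{1,2}_{0,\dv}$ into $L^2_{\dv}$.

\begin{lem}\label{lem:trace}
For $F\in W^{1,2}(\Omega)$,
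\[
\|F\|_{1/2}^2\le C\|F\|_{1,2}\Big(\|F\|_2+\sum_X\|\partial_XF\|_2\Big).
\]
\end{lem}
\begin{proof}
A partition of unity and normal coordinates reduce the claim to compactly supported functions on a half-space. With the Fourier transform in the tangential variables,
\[
\int|\xi||\hat F(\xi,0)|^2d\xi=-2\operatorname{Re}\int_0^\infty\!\!\int|\xi|\,\hat F\cdot\overline{\partial_d\hat F}\,d\xi\,dx_d\le2\|\nabla'F\|_2\|\partial_dF\|_2.\qedhere
\]
\end{proof}

The last tool is the classical theory for quadratic growth. We use it only qualitatively.

\begin{lem}\label{lem:quad}
Let $\vfi$ be quadratic and $\beta=0$.
\begin{itemize}
\item[(a)] For $f\in L^2(\Omega)$, the solution of \eqref{S} lies in $\HH$, and $\|u\|_{2,2}\le C(\vfi,\Omega)\|f\|_2$.
\item[(b)] For $f\in L^2(\Omega_I)$ and $u_0\in W^{1,2}_{0,\dv}$, the solution of \eqref{E} lies in $W^{1,2}(I;L^2_{\dv})\cap L^2(I;\HH)$, and for $t\in I$
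\begin{equation}\label{ut}
\int_0^t\|u_t\|_2^2+2\int_\Omega\vfi(|\D u(t)|)\le2\int_\Omega\vfi(|\D u_0|)+\int_0^t\|f\|_2^2 .
\end{equation}
\end{itemize}
\end{lem}
Part (a) is the case $p=2$, in which the method of tangential differences loses nothing; see \cite{GM,MNR,BKR}. Indeed, differences along the flow of $X$ give $\partial_X\nabla u\in L^2$, and Ne\v cas' inequality gives $\partial_X\pi\in L^2$. The constraint $\dv u=0$ and the tangential components of the system then give the second normal derivative. In (b), estimate \eqref{ut} comes from testing Galerkin approximations with $u_t$. One then applies (a) at a.e.\ time, with the force $f-u_t$.

\section{Proofs of main results}\label{sec:prf}
\subsection{Prologue. The half-space}
This subsection is only a guide to the proof. In a half-space, testing with the tangential Laplacian controls the tangential gradient $\nabla'V$. Testing with $-\PP\Delta u$ controls $\nabla V$, up to boundary errors. By \eqref{q}, a typical error is
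\[
\int_\Omega\int_\Gamma\frac{|\sigma(x)-\sigma(\bar x)|\,|E(y)-E(\bar x)|}{|x-y|^{d+1}}\,dS_y\,dx .
\]
Both differences are based at $\bar x$. Young's inequality for the N-function shifted by $|E(\bar x)|$ therefore bounds the numerator by
\[
\eps|V(x)-V(\bar x)|^2+C_\eps|V(y)-V(\bar x)|^2 .
\]
By Hardy's inequality the first term contributes $C\eps\|\nabla V\|_2^2$. The second contributes the square of the $H^{1/2}$ seminorm of the trace, which is at most $C\|\nabla'V\|_2\|\nabla V\|_2$. So the error can be absorbed.

\subsection{The coercivity estimate}
\begin{prop}\label{prop}
There are positive constants $\Lambda,c,C$, depending only on $\Omega$ and $G$, with the following property. The operator
\[
\K u=-\PP\Delta u-\Lambda\sum_XL_X^2u
\]
maps $\HH$ into $L^2_{\dv}$, and for every quadratic $\vfi$ and every $u\in\HH$,
\begin{equation}\label{coer}
-\int_\Omega\dv\sigma\cdot\K u\ \ge\ c\|V\|_{1,2}^2-C\|V\|_2^2 .
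\end{equation}
\end{prop}
\begin{proof}
The mapping property was noted in Section~\ref{sec:aux}. Since $\vfi$ is quadratic, $\A$ and $\V$ are Lipschitz. So $\sigma,V\in W^{1,2}(\Omega)$, and their traces are $\A(E)$ and $\V(E)$. Quadratic growth is used for nothing else.

\emph{Step 1. An identity for the Stokes operator.} For matrix fields in $W^{1,2}$ let
\[
J(F,H)=\int_\Omega\partial_jF_{ij}\,\partial_kH_{ik}-\partial_kF_{ij}\,\partial_jH_{ik}.
\]
This is a sum of Jacobians, so it vanishes if $F$ or $H$ belongs to $W^{1,2}_0$. By Lemma~\ref{lem:ext}, $J(F,H)=J(F^\flat,H^\flat)$. The symmetry of $\sigma$ gives
\begin{equation}\label{id}
\int_\Omega\dv\sigma\cdot\PP\Delta u=\int_\Omega\partial_k\sigma:\partial_kE+\mathcal R,\qquad \mathcal R=J(\sigma,\nabla u)-\int_\Omega\dv\sigma\cdot\nabla q .
\end{equation}
By \eqref{qparts},
\[
\mathcal R=J\big(\sigma^\flat,(\nabla u)^\flat\big)-\int_\Omega\dv\sigma^\flat\cdot\nabla q+\int_\Omega(\sigma-\sigma^\flat):\nabla^2q .
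\]
For fixed $x$, define two functions of $y\in\Gamma$:
\[
s(y)=|\sigma(y)-\sigma(\bar x)|,\qquad g(y)=|\nabla u(y)-\nabla u(\bar x)| .
\]
We apply \eqref{ext}, then \eqref{q} with $U=\nabla u(\bar x)$, and use $\av g_2\le\av g_1$. The result is
\begin{equation}\label{R1}
|\mathcal R|\le C\int_\Omega\rho^{-2}\Big(\av s_2\av g_1+|\sigma(x)-\sigma(\bar x)|\,\av g_2\Big)\,dx .
\end{equation}

\emph{Step 2. The boundary remainder.} On $\Gamma$ we have $\nabla u=\partial_\nu u\otimes\nu$ and $\nu\cdot\partial_\nu u=\dv u=0$. Therefore
\begin{equation}\label{wall}
\nabla u=2(E\nu)\otimes\nu\qquad\text{on }\Gamma .
\end{equation}
It follows that $g(y)\le C|E(y)-E(\bar x)|+C|y-\bar x||E(\bar x)|$.

Let $\psi=\vfi_{|E(\bar x)|}$ be the shifted N-function, and put
\[
h(y,z)=|V(y)-V(z)|^2+|y-z|^2|V(z)|^2 .
\]
By \eqref{A2} and \eqref{A3},
\begin{equation}\label{shift}
\psi(g(y))+\psi^*(s(y))\le Ch(y,\bar x),\qquad\psi^*(|\sigma(x)-\sigma(\bar x)|)\le C|V(x)-V(\bar x)|^2 .
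\end{equation}

The average $\av\cdot_1$ is just outside the range of \eqref{av1}. To gain a power, we use the weighted Young inequality \eqref{A4}, with $\lambda=\rho(x)/|x-y'|\le1$:
\[
s(y)g(y')\le\lambda^\kappa\psi(g(y'))+\lambda^{-1/2}\psi^*(s(y)).
\]
Integrating in $y$ and $y'$ against the two kernels, and using \eqref{shift}, we get
\[
\av s_2\av g_1\le\av1_2\av{\psi(g)}_{1+\kappa}+\av1_{1/2}\av{\psi^*(s)}_2\le C\av{h(\cdot,\bar x)}_{1+\kappa}.
\]
For the other term, Young's inequality and \eqref{shift} give, for any $\eps>0$,
\[
|\sigma(x)-\sigma(\bar x)|\,\av g_2\le\eps|V(x)-V(\bar x)|^2+C_\eps\av{h(\cdot,\bar x)}_2 .
\]
We insert both bounds in \eqref{R1} and apply \eqref{av1} and \eqref{hardy}. Since $\int_\Gamma|y-z|^{2-d}dS_y\le C$, we obtain
\begin{equation}\label{R2}
|\mathcal R|\le C\eps\|V\|_{1,2}^2+C_\eps\|V\|_{1/2}^2 .
\end{equation}

By \eqref{A5}, $\partial_k\sigma:\partial_kE\ge c|\nabla V|^2$. Fix a small $\eps$ in \eqref{R2}, then apply Lemma~\ref{lem:trace} and Young's inequality. Identity \eqref{id} becomes
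\begin{equation}\label{normal}
\int_\Omega\dv\sigma\cdot\PP\Delta u\ge c_2\|V\|_{1,2}^2-C_2\Big(\|V\|_2^2+\sum_X\|\partial_XV\|_2^2\Big).
\end{equation}

\emph{Step 3. The tangential part.} For a field $v\in C_c^\infty(\Omega)$ we have $\nabla L_Xv=\partial_X\nabla v+O(|v|+|\nabla v|)$. Two integrations by parts give
\[
\Big|\int_\Omega\dv\sigma\cdot L_Xv-\int_\Omega\partial_X\sigma:\nabla v\Big|\le C\int_\Omega|\sigma|(|v|+|\nabla v|).
\]
By density this holds for $v=L_Xu\in W^{1,2}_0$. For this field, $\nabla v=\partial_X\nabla u+H$, where $H$ is linear in $(u,\nabla u)$ with smooth coefficients. Also $\int\partial_X\sigma:H=-\int\sigma:\partial_XH$. Consequently
\[
\int_\Omega\dv\sigma\cdot L_X^2u\ge\int_\Omega\partial_X\sigma:\partial_XE-C\int_\Omega|\sigma|\big(|u|+|\nabla u|+|\nabla^2u|\big).
\]
As in the works on the system without pressure, we use the identity
\begin{equation}\label{second}
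\partial_j\partial_ku_i=\partial_jE_{ik}+\partial_kE_{ij}-\partial_iE_{jk}.
\end{equation}
Together with \eqref{A5}, it gives $|\sigma||\nabla^2u|\le C|V||\nabla V|$. By Young's inequality, \eqref{A1} and \eqref{korn}, we also have $\int|\sigma|(|u|+|\nabla u|)\le C\|V\|_2^2$. Hence
\begin{equation}\label{tang}
\int_\Omega\dv\sigma\cdot L_X^2u\ge c_3\|\partial_XV\|_2^2-C\|V\|_2\|V\|_{1,2}.
\end{equation}

\emph{Step 4. Conclusion.} Let $\Lambda=C_2/c_3$. Multiply \eqref{tang} by $\Lambda$, sum over $X$ and add \eqref{normal}. The tangential terms cancel, and Young's inequality yields \eqref{coer}.
\end{proof}

\subsection{The force and the convective term}
\begin{lem}\label{lem:f}
Let $\vfi$ be quadratic, $u\in\HH$, $f\in C^\infty(\overline\Omega)$ and $\eps\in(0,1)$. Then
\[
\Big|\int_\Omega f\cdot u\Big|\le\eps\|V\|_2^2+C_\eps\F(f),\qquad
\Big|\int_\Omega f\cdot\K u\Big|\le\eps\|V\|_{1,2}^2+C_\eps\F(f).
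\]
\end{lem}
\begin{proof}
Consider (F1). The first bound follows from Young's inequality and \eqref{korn}. For the second, write $\int f\cdot\PP\Delta u=\int\PP f\cdot\Delta u$ and integrate by parts once in each term. By \eqref{wall},
\[
\Big|\int_\Omega f\cdot\K u\Big|\le C\int_\Omega\big(|f|+|\nabla f|+|\nabla\PP f|\big)\big(|u|+|\nabla u|\big)+2\int_\Gamma|\PP f||E|\,dS.
\]
Apply Young's inequality to both integrals. The terms containing $u$ are bounded by \eqref{korn} and by $\int_\Gamma\vfi(|E|)\le C\|V\|_{1,2}^2$. The terms containing $f$ are bounded by \eqref{helm} and by the trace inequality in $W^{1,1}$:
\[
\int_\Gamma\vfi^*(|\PP f|)\le C\int_\Omega\vfi^*(|\PP f|)+(\vfi^*)'(|\PP f|)|\nabla\PP f|\le C\F(f).
\]

In case (F2), we have $(1+|E|)^r\le C(1+|V|^2)$ and $|\nabla E|\le C(1+|E|)^{1-r/2}|\nabla V|$. Korn's inequality, \eqref{second} and Young's inequality give
\[
\|u\|_{1,r}^r\le C(1+\|V\|_2^2),\qquad\|u\|_{2,r}^r\le C(1+\|V\|^2_{1,2}).
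\]
Since $\PP$ is bounded on $L^r$, we have $\|\K u\|_r\le C\|u\|_{2,r}$. Both claims follow.
\end{proof}

\begin{lem}\label{lem:conv}
Let $d=3$ and $b,u\in\HH$. Let $s_1,s_2\in(1,6]$ and $s_3\in(\frac32,6]$ satisfy $\frac1{s_1}+\frac1{s_2}+\frac1{s_3}=1$. Then
\[
\Big|\int_\Omega(b\cdot\nabla u)\cdot\K u\Big|\le C\|\D b\|_{s_1}\|E\|_{s_2}\big(\|E\|_{s_3}+\|E\|_{L^{2s_3/3}(\Gamma)}\big).
\]
\end{lem}
\begin{proof}
Both $b\cdot\nabla u$ and $u\otimes b$ belong to $W^{1,2}_0$. As $b$ is solenoidal,
\[
-\int_\Omega(b\cdot\nabla u)\cdot\Delta u=\int_\Omega\partial_kb_j\,\partial_ju_i\,\partial_ku_i .
\]
For $v=L_Xu$ we have
\[
\partial_X(b\cdot\nabla u)=b\cdot\nabla v+O\big((|b|+|\nabla b|)(|u|+|\nabla u|)\big),\qquad\int_\Omega(b\cdot\nabla v)\cdot v=0.
\]
So the terms with $\Delta u$ and $L^2_Xu$ are bounded by $C\int(|b|+|\nabla b|)(|u|+|\nabla u|)^2$. The inequalities of H\"older, Poincar\'e and Korn bound this as required.

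For the Stokes pressure, use \eqref{qparts}, then \eqref{q} with $U=0$, and \eqref{wall}:
\[
\Big|\int_\Omega(b\cdot\nabla u)\cdot\nabla q\Big|=\Big|\int_\Omega u\otimes b:\nabla^2q\Big|\le C\int_\Omega\frac{|b|}\rho\,\frac{|u|}\rho\,\av{|E|}_2 .
\]
The inequalities of H\"older, Hardy and Korn, together with \eqref{av2}, finish the proof.
\end{proof}

\subsection{Approximation}
For integers $k\ge2$ define
\[
\tau_k(t)=\frac{kt+1}{k+t},\qquad\vfi^{[k]}(t)=\int_0^ta(\tau_k(s))\,s\,ds .
\]
The corresponding objects are $\A_k$, $\V_k$ and $\F_k$. The number $\tau_k(t)$ lies between $1$ and $t$, and also in $[1/k,k]$. Moreover $0\le t\tau_k'/\tau_k\le1$. Hence:
\begin{itemize}
\item $\vfi^{[k]}$ is quadratic and satisfies Assumption~\ref{ass} with the same $G$;
\item $(\vfi^{[k]})'(1)=\vfi'(1)$;
\item the lower bound in (F2), if assumed, holds for $\vfi^{[k]}$ with a constant independent of $k$;
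\item $\vfi^{[k]}$, $(\vfi^{[k]})^*$, $\A_k$, $\V_k$ converge locally uniformly to $\vfi$, $\vfi^*$, $\A$, $\V$.
\end{itemize}
In particular, $\K$ and the constants in Proposition~\ref{prop} and Lemmas~\ref{lem:f} and~\ref{lem:conv} do not depend on $k$.

By density and a diagonal argument, we choose smooth forces $f_k\to f$ in $L^1$ with $\F_k(f_k)\to\F(f)$. In the evolutionary case we choose them with $f_k\to f$ in $L^2(\Omega_I)$ and $\int_I\F_k(f_k)\to\int_I\F(f)$. We then also choose $u_{0,k}\in C^\infty_{c,\dv}$ with $u_{0,k}\to u_0$ in $W^{1,2}$ and $\int\vfi^{[k]}(|\D u_{0,k}|)\to\int\vfi(|\D u_0|)$.

The next lemma covers the stationary case too, with $u_k$ independent of time.

\begin{lem}\label{lem:comp}
Let $u_k\in L^2(I;\HH)$. Suppose that $\V_k(\D u_k)$ is bounded in $L^2(I;W^{1,2})$ and $\partial_tu_k$ is bounded in $L^2(\Omega_I)$. Then, along a subsequence,
\begin{gather*}
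(u_k,\nabla u_k,\A_k(\D u_k))\to(u,\nabla u,\A(\D u))\quad\text{in }L^1(\Omega_I)\text{ and a.e.},\\
\V_k(\D u_k)\rightharpoonup\V(\D u)\quad\text{in }L^2(I;W^{1,2}).
\end{gather*}
Moreover $\vfi(|\nabla u|)\in L^1(\Omega_I)$, and $u(t)\in W^{1,\vfi}_{0,\dv}$ for a.e.\ $t$.
\end{lem}
\begin{proof}
Let $s=1+1/G$. For $t\ge1$, both $\vfi^{[k]}(t)$ and $(\vfi^{[k]})^*(t)$ are at least $ct^s$, with $c>0$ independent of $k$. By \eqref{A1} and \eqref{korn}, $\nabla u_k$ and $\A_k(\D u_k)$ are bounded in $L^s(\Omega_I)$. So a subsequence of $u_k$ converges in $L^1(\Omega_I)$ to some $u$.

For each $\eps>0$ there is $C_\eps$, depending on $\vfi$ but not on $k$, such that
\[
|P-Q|\le\eps\big(1+|\V_k(P)|^2+|\V_k(Q)|^2\big)+C_\eps|\V_k(P)-\V_k(Q)|^2 .
\]
For large $|P|+|Q|$ this follows from the uniform superlinear growth. For $|P|+|Q|\le\eps$ it is trivial. In between it follows from \eqref{A2}, because $a\circ\tau_k$ is bounded below on compact subsets of $(0,\infty)$, uniformly in $k$.

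Hence $\D u_k$ is equicontinuous in $L^1(\Omega'\times I)$ under translations in space, for every $\Omega'\Subset\Omega$. Any fixed spatial mollification of $\D u_k$ converges in $L^1(\Omega'\times I)$, because $u_k$ does. With the $L^s$ bound, this gives $\D u_k\to\D u$ in $L^{\tilde s}(\Omega_I)$ for $1<\tilde s<s$. By Korn's inequality the same holds for $\nabla u_k$. The remaining claims follow from the theorems of Vitali and Fatou and from weak compactness.
\end{proof}

In the proofs below, $E$ and $V$ stand for $\D u_k$ and $\V_k(\D u_k)$.

\subsection{Proof of Theorem \ref{th1}}
Let $u_k\in\HH$ solve \eqref{S} with $\A_k$ and $f_k$, as in Lemma~\ref{lem:quad}. Testing with $u_k$ and using Lemma~\ref{lem:f} gives $\|V\|_2^2\le C\F_k(f_k)$. Since $\dv\A_k(\D u_k)\in L^2$, the equation can be tested with any element of $L^2_{\dv}$, in particular with $\K u_k$. Proposition~\ref{prop} and Lemma~\ref{lem:f} give
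\[
\|V\|_{1,2}^2\le C\F_k(f_k).
\]
By Lemma~\ref{lem:comp}, a subsequence converges to a weak solution, which obeys the estimate by lower semicontinuity. Weak solutions are unique, so the theorem is proved.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem~\ref{th1} with (F2) gives $\V(\D u)\in W^{1,2}\subset L^6$, so $\nabla u\in L^{3p}$. Put $\mu=(\delta+|\D u|)^{(p-2)/2}$. In the cases stated, the chain rule and \eqref{second} give
\[
|\nabla^2u|\le C\mu^{-1}|\nabla\V(\D u)|,\qquad\text{and, if $\delta>0$,}\qquad|\nabla\pi-f|\le C\mu|\nabla\V(\D u)|.
\]
H\"older's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}
Let $u_k$ be the solution from Lemma~\ref{lem:quad}(b) with stress $\A_k$, initial value $u_{0,k}$ and a force $g\in L^2(\Omega_I)$. Put
\[
y(t)=\frac12\|\nabla u_k\|_2^2+\frac\Lambda2\sum_X\|\partial_Xu_k\|_2^2\ \sim\ \|\nabla u_k\|_2^2 .
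\]
Mollification in time shows that $y$ is absolutely continuous, with
\[
y'=-\int_\Omega\partial_tu_k\cdot\Big(\Delta u_k+\Lambda\sum_X\partial_X^2u_k\Big).
\]
We have $\partial_tu_k\in L^2_{\dv}$ and $L_X^2u_k=\partial_X^2u_k+O(|u_k|+|\nabla u_k|)$. So testing with $\K u_k$ and applying Proposition~\ref{prop} gives, for a.e.\ $t$,
\begin{equation}\label{ode}
y'+c\|V\|_{1,2}^2\le C\|V\|_2^2+C\|\partial_tu_k\|_2\|\nabla u_k\|_2+\int_\Omega g\cdot\K u_k .
\end{equation}

Take $g=f_k$. Estimate \eqref{ut} bounds $\int_I\|\partial_tu_k\|_2^2$ and $\sup_I\|V\|_2^2$ by the data. Lemma~\ref{lem:f} and Gronwall's inequality then give \eqref{est} for $u_k$ and $\vfi^{[k]}$, with $C$ independent of $k$. We conclude by Lemma~\ref{lem:comp}, lower semicontinuity and uniqueness.\qed

\subsection{Proof of Theorem \ref{th3}}
Constants may now depend on $\vfi$, on $T$ and on the data, and in part (a) on the given solution. They never depend on $k$. We write
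\[
Y=1+\|\nabla u_k\|_2^2,\qquad Z=1+\|V\|_2^2,\qquad W=1+\|V\|_{1,2}^2 .
\]
The Sobolev, trace and interpolation inequalities give
\begin{equation}\label{sob}
\|V\|_6^2+\|V\|_{L^4(\Gamma)}^2\le CW,\qquad\|V\|_3^2+\|V\|^2_{L^2(\Gamma)}\le C(ZW)^{1/2}.
\end{equation}

\subsubsection*{Step 1. The stationary case}
Lowering $p$ if necessary, we may assume that $9/5<p\le2$. Since $1\le\tau_k(t)\le t$ for $t\ge1$, we have $|E|^p\le C(1+|V|^2)$.

Let $u$ be a weak solution, and choose $b_k\in C^\infty_{c,\dv}$ with $b_k\to u$ in $W^{1,p}$. By the theory of monotone operators and Lemma~\ref{lem:quad}(a), the problem
\[
-\dv\A_k(\D u_k)+b_k\cdot\nabla u_k+\nabla\pi_k=f_k
\]
has a solution $u_k\in\HH$. Testing with $u_k$ gives $Z\le C$. Hence, by \eqref{sob},
\[
\|E\|_p\le C,\qquad\|E\|_{3p}+\|E\|_{L^{2p}(\Gamma)}\le CW^{1/p}.
\]
Apply Lemma~\ref{lem:conv} with $s_1=p$ and $s_3=3p$. Then $\frac1{s_2}=\frac{1-\theta}p+\frac\theta{3p}$ with $\theta=\frac{7-3p}2\in(0,1)$. Testing with $\K u_k$ gives
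\[
W\le C+CW^{\frac{1+\theta}p},\qquad\frac{1+\theta}p=\frac{9-3p}{2p}<1 .
\]
So $W\le C$. By Lemma~\ref{lem:comp}, a subsequence converges to a weak solution $v$ of the problem with drift term $u\cdot\nabla v$, and $\V(\D v)\in W^{1,2}(\Omega)$.

The field $u$ solves the same problem. For $p\ge9/5$ the convective form is continuous on $(W^{1,p})^3$, so we may test the difference with $z=u-v$. Since $\int(u\cdot\nabla z)\cdot z=0$, strict monotonicity gives $z=0$. This proves (a).

\subsubsection*{Step 2. Approximate evolutionary solutions}
For (b) we may assume that $p=11/5$. Since $\tau_k(t)\ge\frac12\min\{t,k\}$, we have
\begin{equation}\label{low}
|V|^2\ge c\min\{|E|,k\}^{1/5}|E|^2\qquad\text{where }|E|\ge1 .
\end{equation}
In particular $|E|\le C(1+|V|)$.

Fix a continuous $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let
\[
\chi_k(v)=\chi\big(k^{-1/100}\|\nabla v\|_3\big).
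\]
To $v\in L^2(I;W^{1,3}_{0,\dv})$ assign the solution from Lemma~\ref{lem:quad}(b) with $\A_k$, $u_{0,k}$ and the force
\[
g=f_k-\chi_k(v)\,v\cdot\nabla v .
\]
This force is bounded in $L^\infty(I;L^2)$ independently of $v$. It depends continuously on $v$ in $L^2(\Omega_I)$. By Lemma~\ref{lem:quad} and the Aubin--Lions lemma, the solution map has relatively compact range. By monotonicity it is continuous into $L^2(\Omega_I)$, and hence into $L^2(I;W^{1,3})$. Schauder's theorem provides a fixed point $u_k$.

Testing with $u_k$ removes the convective term. With Lemma~\ref{lem:f} and $Y\le CZ$ we get
\begin{equation}\label{energy}
\int_I(Y+Z)\,dt\le C .
\end{equation}

\subsubsection*{Step 3. The convective term}
We claim that, for a.e.\ $t$,
\begin{equation}\label{claim}
\chi_k(u_k)\Big|\int_\Omega(u_k\cdot\nabla u_k)\cdot\K u_k\Big|\le C(YZ)^{2/5}W^{3/5}.
\end{equation}
Apply Lemma~\ref{lem:conv} with $s_1=s_2=66/23$ and $s_3=3p/2=33/10$. The left-hand side of \eqref{claim} is then at most $C\chi_k(u_k)\,\Phi(E)\Psi(E)$, where
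\[
\Phi(e)=\|e\|_{66/23}^2,\qquad\Psi(e)=\|e\|_{3p/2}+\|e\|_{L^p(\Gamma)} .
\]

Suppose first that $W>k^{1/5}$. If $\chi_k(u_k)\ne0$, then $\Phi(E)\le Ck^{1/50}\le CW^{1/10}$. Also $\Psi(E)\le CW^{1/2}$ by \eqref{sob}. So \eqref{claim} holds.

Suppose now that $W\le k^{1/5}$. Write $|E|\le e_1+e_2$, where $e_1=\min\{|E|,k\}$ and $e_2=|E|\mathbf 1_{\{|E|>k\}}$. By \eqref{low},
\[
e_1^p\le C(1+|V|^2),\qquad e_2\le Ck^{-1/10}|V| .
\]
So \eqref{sob} gives $\Phi(e_2)+\Psi(e_2)\le C$ and $\Psi(e_1)\le C(ZW)^{5/22}$. We have
\[
\frac45+\frac{19}{50}+\frac{41}{50}=2,\qquad\frac45\cdot\frac12+\frac{19}{50}\cdot\frac1p+\frac{41}{50}\cdot\frac1{3p}=2\cdot\frac{23}{66},
\]
and so H\"older's inequality gives
\[
\Phi(e_1)\le\|e_1\|_2^{4/5}\|e_1\|_p^{19/50}\|e_1\|_{3p}^{41/50}\le CY^{2/5}Z^{19/110}W^{41/110}.
\]
Since $Y,Z,W\ge1$, the bounds for $e_1$ also hold for $E$. Their product is \eqref{claim}.

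\subsubsection*{Step 4. Conclusion}
We insert \eqref{claim} and Lemma~\ref{lem:f} in \eqref{ode}. Young's inequality gives
\[
y'+cW\le CZ(1+y)+C\|\partial_tu_k\|_2Y^{1/2}+C\F_k(f_k).
\]
Let $\Theta=\sup_IY+\int_IW\,dt$, which is finite for each $k$. Gronwall's inequality and \eqref{energy} yield
\[
\Theta\le C\big(1+\|\partial_tu_k\|_{L^2(\Omega_I)}\big).
\]
On the other hand, Korn's inequality and \eqref{sob} give $\|\nabla u_k\|_6^2\le CW$. Therefore
\[
\|u_k\cdot\nabla u_k\|_2^2\le\|u_k\|_6^2\|\nabla u_k\|_2\|\nabla u_k\|_6\le CY(YW)^{1/2}.
\]
By \eqref{ut} and \eqref{energy},
\[
\|\partial_tu_k\|^2_{L^2(\Omega_I)}+\sup_IZ\le C\Theta^{3/2}.
\]
Hence $\Theta\le C\Theta^{3/4}$, and all these quantities are bounded uniformly in $k$.

Apply Lemma~\ref{lem:comp}. The bounds also give $u_k\to u$ in $L^2(\Omega_I)$. Since $\|\nabla u_k\|_3$ is bounded in $L^2(I)$, we have $\chi_k(u_k)\to1$ in measure. So $u$ is a weak solution of \eqref{E}, and the left-hand side of \eqref{est} is finite.

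Finally, let $\inf\vfi''>0$ and let $v$ be another weak solution. By parabolic interpolation, $u,v\in L^{11/3}(\Omega_I)$. So $u\otimes u$ and $v\otimes v$ lie in $L^{11/6}(\Omega_I)\subset L^{\vfi^*}(\Omega_I)$, and the difference of the equations can be tested with $z=v-u$. This gives
\[
\frac12\frac d{dt}\|z\|_2^2+c\|\nabla z\|_2^2\le\|\nabla u\|_3\|z\|_2\|z\|_6\le\frac c2\|\nabla z\|_2^2+C\|\nabla u\|_3^2\|z\|_2^2 .
\]
Since $\nabla u\in L^2(I;L^6)$, Gronwall's inequality gives $z=0$.\qed

\section{Concluding remarks}\label{sec:rem}
Theorems~\ref{th1} and~\ref{th2} also hold for the symmetric $\vfi$-Laplacian of \cite{BK} with our $\A$ and zero Dirichlet data, that is, without the pressure and the constraint. In the proofs one replaces $\PP$ by the identity and $q$ by $0$. Formula \eqref{wall} becomes $\nabla u=(2E\nu-(E\nu\cdot\nu)\nu)\otimes\nu$. This gives a global version of the estimate in \cite[Theorem~1]{BK}, without the hypothesis that $\vfi''$ be almost increasing.

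We have not tried to minimize the smoothness of $\Gamma$, and polyhedral domains are not covered. Nor do we address the H\"older continuity of $\nabla u$ discussed in \cite{BK}.

\section{Appendix -- Orlicz growths}
\subsection{Shifted N-functions}
For $b\ge0$, the shifted N-function of \cite{DE} is
\[
\vfi_b(t)=\int_0^t\vfi'(b+s)\frac s{b+s}\,ds .
\]
The quotient $t\vfi_b''(t)/\vfi_b'(t)$ is a convex combination of $1$ and $(b+t)\vfi''(b+t)/\vfi'(b+t)$. So $\vfi_b$ satisfies Assumption~\ref{ass} with the same $G$. The same is true of $(\vfi_b)^*$, whose derivative is the inverse of $\vfi_b'$. Consequently each $\psi\in\{\vfi_b,(\vfi_b)^*\}$ satisfies
\begin{equation}\label{A0}
\psi(\mu t)\le\mu\,\psi(t),\qquad\psi(t/\mu)\le\mu^{-1-G}\psi(t)\qquad(0<\mu\le1).
\end{equation}

The following relations are from \cite{DE}; see also \cite[Section~7]{BK}. They hold for all symmetric matrices $P,Q$, with constants depending only on $G$:
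\begin{gather}
\A(P):P=|\V(P)|^2\sim\vfi(|P|)\sim\vfi^*(|\A(P)|),\label{A1}\\
\begin{aligned}
|\V(P)-\V(Q)|^2&\sim(\A(P)-\A(Q)):(P-Q)\sim a(|P|+|Q|)|P-Q|^2\\
&\sim\vfi_{|Q|}(|P-Q|)\sim(\vfi_{|Q|})^*(|\A(P)-\A(Q)|),
\end{aligned}\label{A2}\\
\vfi_b(\lambda b)\le C\lambda^2\vfi(b)\qquad(0\le\lambda\le1).\label{A3}
\end{gather}

Let $\kappa=1/(2+2G)$. Write $st\le\psi(\mu t)+\psi^*(s/\mu)$ and apply \eqref{A0} with $\mu=\lambda^\kappa$. This gives the weighted Young inequality
\begin{equation}\label{A4}
st\le\lambda^\kappa\psi(t)+\lambda^{-1/2}\psi^*(s)\qquad(s,t\ge0,\ 0<\lambda\le1).
\end{equation}
If $\vfi$ is quadratic and $E\in W^{1,2}$, then \eqref{A2} gives, a.e.\ and for any directional derivative $\partial$,
\begin{equation}\label{A5}
\partial\sigma:\partial E\sim|\partial V|^2\sim a(|E|)|\partial E|^2,\qquad|\sigma||\partial E|\sim|V||\partial V| .
\end{equation}
All these terms vanish a.e.\ on $\{E=0\}$.

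\subsection{Korn's inequality and the Helmholtz projection}
The modular inequalities of Korn and Poincar\'e \cite[Section~6]{DRS} state that, for $u\in W_0^{1,\vfi}(\Omega)$,
\begin{equation}\label{korn}
\int_\Omega\vfi(|u|)+\vfi(|\nabla u|)\le C(\Omega,G)\int_\Omega\vfi(|\D u|).
\end{equation}
We also used that, for $f\in C^\infty(\overline\Omega)$,
\begin{equation}\label{helm}
\int_\Omega\vfi^*(|\PP f|)+\vfi^*(|\nabla\PP f|)\le C(\Omega,G)\int_\Omega\vfi^*(|f|)+\vfi^*(|\nabla f|).
\end{equation}
To see this, given $(f_0,f_1)$, let $w$ solve
\[
\int_\Omega w\cdot\zeta+\nabla w:\nabla\zeta=\int_\Omega f_0\cdot\zeta+f_1:\nabla\zeta\qquad\text{for all }\zeta\in C^\infty(\overline\Omega).
\]
By the $L^s$ theory of the Neumann problem, the map $(f_0,f_1)\mapsto w$ is bounded from $L^s$ to $W^{1,s}$, and $\PP$ is bounded on $W^{1,s}$, for all $1<s<\infty$. So $(f_0,f_1)\mapsto(\PP w,\nabla\PP w)$ is bounded on all these $L^s$. The modular form of the Marcinkiewicz theorem \cite{Zyg} shows that it is bounded in the $\vfi^*$-modular, with a constant depending only on $\Omega$ and $G$. For $(f_0,f_1)=(f,\nabla f)$ we have $w=f$, which gives \eqref{helm}.

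\subsection{Examples}
Assumption~\ref{ass} holds for \eqref{model}. For $p>1$ and $\delta\ge0$ it also holds for the viscosities
\[
a(t)=\delta+t^{p-2},\qquad a(t)=(\delta+t^2)^{\frac{p-2}2},\qquad a(t)=(\delta+t)^{p-2}\ln(e+t).
\]
The first family contains the Smagorinsky model ($p=3$) and Ladyzhenskaya's quartic model ($p=4$). Theorem~\ref{th3} applies to both.

\end{document}
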